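# Jordan's theorem for braided fusion categories, and the exponent of a Hopf algebra

Claude

*Autonomous unpublished manuscript*

**Abstract** We show that a braided fusion category generated by an object of Frobenius-Perron dimension $d$ is pointed up to an index depending only on $d$. We assume no unitary or spherical structure, and our bounds are explicit: for integer $d$, every simple object has dimension at most $\exp(O(d^{25}))$. The proof applies the cyclotomic method which eliminates vines of principal graphs to all eigenvalues of a fusion graph at once. A divisibility test on the same eigenvalues shows that the exponent of a semisimple Hopf algebra divides the square of its dimension, improving the cube obtained by Etingof-Gelaki.

## 1 Introduction

A basic problem about fusion categories is to describe those generated by an object of a given dimension $d$. For braided categories with $d<2$ this was done in [FK93]; see [EM18] for a non-braided extension. For representation categories of finite groups and arbitrary $d$, the qualitative answer is Jordan's theorem [Jor78]: a finite subgroup of $GL_d(\mathbb C)$ has an abelian subgroup of bounded index. This paper uses the number theory of [Lox72, CG94, CMS10, PT10] to prove the corresponding statement for every braided fusion category.

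We work over $\mathbb C$, and write $d_Y$ for the Frobenius-Perron dimension of $Y$. Our main result is as follows.

**Theorem 1.1** *For each $d\ge1$ there are constants $m(d)$ and $J(d)$, given in Table A, with the following property. Let $\mathcal C$ be a braided fusion category generated by an object $X$ with $d_X=d$.*

(1) *Every simple object $Y$ of $\mathcal C$ satisfies $d_Y\le d^{m(d)}$. For integers $d$, this bound is $\exp(O(d^{25}))$.*

(2) *There are a connected étale algebra $A\in\mathcal C$ and a pointed fusion subcategory $\mathcal P$ of the category $\mathcal C_A^0$ of local modules such that*
$$d_A\le J(d),\qquad \operatorname{FPdim}\mathcal C\le J(d)\operatorname{FPdim}\mathcal P.$$

**Corollary 1.2** *Fix $d$. Up to equivalence, only finitely many braided fusion categories generated by an object of dimension $d$ satisfy either of the following conditions:*

(a) *$\mathcal C$ is not pointed, and its only fusion subcategories are $\mathrm{Vec}$ and $\mathcal C$;*

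(b) *$\mathcal C$ has no nontrivial invertible object and no nontrivial Tannakian subcategory.*

For $\mathcal C=\operatorname{Rep}(G)$, part (1) of the theorem is equivalent to Jordan's theorem by [IP64]. Since we never use positivity of categorical dimensions, the theorem covers categories with no unitary Galois conjugate. It also covers all semisimple quasitriangular Hopf algebras, whose representation categories are not known to be unitary.

The hypotheses are necessary. The categories $SU(2)_k$ show that the constants must depend on $d$ itself, not just on an upper bound for $d$. The categories $\mathrm{Fib}^{\boxtimes n}\rtimes\mathbb Z/n$ show that (1) fails without a braiding. The symmetric groups show that for integer $d$, the bound in (1) must be at least $\exp(c\,d\log d)$.

Our method comes from the elimination of vines by Calegari-Morrison-Snyder [CMS10] and Penneys-Tener [PT10]. There, certain eigenvalues of a principal graph must be cyclotomic integers. The theorems of Cassels and Loxton say that a small cyclotomic integer is a short sum of roots of unity, and this gives an effective bound on the length of the graph. We use the same two facts to bound the diameter of a fusion graph, after adding edges for the Galois conjugates of the generator. The new step is a test which decides whether a short sum of roots of unity vanishes, using a polynomial of bounded degree in its conjugates.

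Our second result concerns the exponent of a semisimple Hopf algebra $H$. Kashina [Kas99] conjectured that $\exp(H)$ divides $\dim H$. The best general bound we know of is that $\exp(H)$ divides $(\dim H)^3$, due to Etingof-Gelaki [EG99]. For an integral fusion category of dimension $n$, Ng-Schauenburg [NS07] showed that the Frobenius-Schur exponent divides $n^4$. In the group-theoretical case they obtained $n^2$, and showed that this is attained.

**Theorem 1.3** *The exponent of a semisimple Hopf algebra of dimension $n$ divides $n^2$. The Frobenius-Schur exponent of an integral fusion category of dimension $n$ divides $4n^2$, and it divides $n^2$ if $n$ is odd.*

Since $\exp D(H)=\exp H$, this proves Kashina's conjecture for the Drinfeld double of every semisimple Hopf algebra. We do not prove her conjecture in general.

Section 2 collects what we need about fusion graphs, cyclotomic integers, modular data, and centralizers. In Section 3, Subsection 3.1 gives the vanishing test and the constant $m(d)$, Subsection 3.2 treats categories whose simple objects have bounded dimension, and Subsection 3.3 proves Theorem 1.1. Section 4 proves Theorem 1.3.

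## 2 Background

### 2.1 Fusion graphs

Let $\mathcal C$ be a braided fusion category. A *character* is a ring homomorphism $\chi\colon K_0(\mathcal C)\to\mathbb C$. The numbers $\chi(X)$ are the eigenvalues of the graph of fusion with $X$. We use the following standard facts.

- $K_0(\mathcal C)\otimes\mathbb C$ is the algebra of all functions on the finite set of characters.
- $\chi(Y^*)=\overline{\chi(Y)}$ and $|\chi(Y)|\le d_Y$.
- If $\chi\ne\chi'$, then $\sum_Y\chi'(Y)\chi(Y^*)=0$, the sum being over the simple objects.
- The functions supported at the character $\operatorname{FPdim}$ are the multiples of $\sum_Y d_YY$.

**Definition 2.1** *An object $X$ generates $\mathcal C$ if every simple object is a summand of some $X^{\otimes j}$ with $j\ge0$.*

**Lemma 2.2** (Compare [GS19]) *Suppose $X$ generates $\mathcal C$. If $\chi(X)=d_X$, then $\chi=\operatorname{FPdim}$. Consequently $d_Y\in\mathbb Q(d_X)$ for all $Y$.*

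**Proof** We have $\chi(X^{\otimes j})=d_X^j$. Equality in the triangle inequality gives $\chi(Y)=d_Y$ for each summand $Y$ of $X^{\otimes j}$. For the second claim, apply this to $\sigma\circ\operatorname{FPdim}$, where $\sigma$ is any automorphism of $\overline{\mathbb Q}$ fixing $d_X$. □

### 2.2 Background from Loxton

By [dBG91, CG94, ENO05], all character values are cyclotomic integers. A Galois conjugate of a character is again a character, so all conjugates of $\chi(Y)$ have absolute value at most $d_Y$. The next result is Loxton's sharpening of work of Cassels [Cas69].

**Theorem 2.3** (From [Lox72]) *There is an integer-valued function $L(B)\ge2$, with $L(B)=O_\varepsilon(B^{2+\varepsilon})$ for every $\varepsilon>0$, such that each cyclotomic integer whose conjugates have absolute value at most $B$ is a sum of at most $L(B)$ roots of unity.*

We write $\mu_N$ for the group of $N$th roots of unity, and $\zeta_N$ for a generator.

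### 2.3 Background on modular data

**Theorem 2.4** (From [dBG91, CG94, DLN15]) *Let $s$ be the normalized $S$-matrix of a modular category.*

(1) *The maps $\chi_W(Y)=s_{YW}/s_{\mathbf 1W}$, for $W$ simple, are distinct and are all the characters.*

(2) *The entries of $s$ lie in $\mathbb Q^{ab}$. For each $\sigma\in\operatorname{Gal}(\mathbb Q^{ab}/\mathbb Q)$ there are a permutation $\hat\sigma$ of the simple objects and signs $\epsilon(Y)$ with*
$$\sigma(s_{YW})=\epsilon(Y)\,s_{\hat\sigma Y,W}=\epsilon(W)\,s_{Y,\hat\sigma W}.\tag{2.1}$$
*In particular, $\sigma\circ\chi_W=\chi_{\hat\sigma W}$.*

(3) *If the category is the Drinfeld center of a spherical fusion category, then the twists satisfy $\theta_{\hat\sigma W}=\sigma^2(\theta_W)$.*

**Remark 2.5** *Every fusion category $\mathcal C$ has a sphericalization $\tilde{\mathcal C}$ [ENO05]. This is a spherical fusion category with a tensor functor to $\mathcal C$ which maps the simple objects onto the simple objects. A braiding on $\mathcal C$ lifts to $\tilde{\mathcal C}$, because the double dual functor is braided.*

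### 2.4 Background on centralizers

We write $\mathcal F'$ for the centralizer of a fusion subcategory $\mathcal F\subseteq\mathcal C$.

**Theorem 2.6** (From [DGNO10, ENO11, DMNO13]) *Let $\mathcal C$ be a braided fusion category.*

(1) $\operatorname{FPdim}\mathcal F\cdot\operatorname{FPdim}\mathcal F'\ge\operatorname{FPdim}\mathcal C$.

(2) *Let $\mathcal E\subseteq\mathcal C'$ be a fusion subcategory, $\operatorname{Rep}(G)$ its maximal Tannakian subcategory, and $A=\operatorname{Fun}(G)$. Then $\mathcal C_A=\mathcal C_A^0$ is a braided fusion category of dimension $\operatorname{FPdim}\mathcal C/|G|$. The free module functor $\Psi\colon\mathcal C\to\mathcal C_A$ is braided and surjective, and it sends $\mathcal E$ onto $\mathrm{Vec}$ or $\mathrm{sVec}$. For simple $Y$, the simple summands of $\Psi(Y)$ all have the same dimension.*

(3) *If $\delta$ generates a copy of $\mathrm{sVec}$ in $\mathcal C'$, then $\delta\otimes Y\not\cong Y$ for every simple $Y$.*

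(4) *Let $A$ be a connected étale algebra. A connected étale algebra $B$ in $\mathcal C_A^0$ is also one in $\mathcal C$, where its dimension is $d_A$ times larger. Moreover $(\mathcal C_A^0)_B^0\simeq\mathcal C_B^0$.*

## 3 Effective constants

### 3.1 The general case

We first show that Galois conjugation permutes the simple objects. For modular categories such permutations appear in [FGSS94], and closely related actions on premodular categories are studied in [PSYZ24, Sch26].

**Proposition 3.1** *Suppose $K\subset\mathbb Q^{ab}$ is a field containing $d_Y$ for all $Y\in\mathcal C$, and let $\sigma\in\operatorname{Gal}(\mathbb Q^{ab}/K)$. For each simple $Y$ there is a unique simple $Y^\sigma$ such that*
$$\chi(Y^\sigma)=\sigma(\chi(Y))\quad\text{for all characters }\chi.$$
*This defines an action on $K_0(\mathcal C)$ by ring automorphisms which preserve duals and dimensions.*

**Proof** Characters separate the elements of $K_0(\mathcal C)$, so only existence needs proof. Characters of $K_0(\mathcal C)$ pull back to characters of $K_0(\tilde{\mathcal C})$. Hence by Remark 2.5 we may assume $\mathcal C$ is spherical.

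The braiding embeds $\mathcal C$ in the modular category $\mathcal Z=Z(\mathcal C)$. The forgetful functor preserves Frobenius-Perron dimensions, so those of $\mathcal Z$ lie in $K$.

Let $o$ be the simple object of $\mathcal Z$ with $\chi_o=\operatorname{FPdim}$. As $\sigma$ fixes this character, $\hat\sigma o=o$. Take $W=o$ in (2.1) and divide by $s_{\mathbf 1o}$ to get
$$\epsilon(Y)\,d_{\hat\sigma Y}=\epsilon(o)\,d_Y.$$
Thus $\epsilon$ is constant and $\hat\sigma$ preserves dimensions. In particular, $g=\hat\sigma\mathbf 1$ is invertible. By (2.1) again,
$$\sigma(\chi_W(Y))=\frac{s_{\hat\sigma Y,W}}{s_{g,W}}=\chi_W(g^*\otimes\hat\sigma Y).$$
Set $Y^\sigma=g^*\otimes\hat\sigma Y$.

Now $K_0(\mathcal C)\otimes\mathbb C$ is a unital subalgebra of the functions of $W$. It therefore consists of all functions which are constant on the classes of some partition. If the function $W\mapsto\chi_W(Y)$ is constant on these classes, so is its composite with $\sigma$. Hence $Y\in\mathcal C$ implies $Y^\sigma\in\mathcal C$. Finally, every character of $K_0(\mathcal C)$ is the restriction of some $\chi_W$. □

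We call the objects $X^\sigma$ the *conjugates* of $X$. When $K$ is real, $X^*$ is one of them.

The next lemma is our vanishing test. Splitting a sum of roots of unity one prime at a time goes back to Mann [Man65] and Cassels [Cas69]. The point here is that the bounds are independent of $N$.

**Lemma 3.2** (Vanishing test) *Let $r\ge2$, let $f$ be even, and let $N$ be a multiple of $f$. There is a set $\mathcal L$ of at most $2r^6(r^2+f)$ maps $\ell\colon\mathbb Q(\zeta_N)\to\mathbb Q(\zeta_f)$, each linear over $\mathbb Q(\zeta_f)$, such that:*

(1) *each $\ell\in\mathcal L$ sends $\mu_N$ into $\mu_f\cup\{0\}$;*

(2) *if $\beta\ne0$ is a sum of at most $r$ elements of $\mu_N$, then $\ell(\beta\bar\beta)\ne0$ for some $\ell\in\mathcal L$.*

**Proof** Let $P$ be the set of primes dividing $N$ but not $f$, and put $N_0=f\prod_{p\in P}p$. Let $\pi\colon\mathbb Q(\zeta_N)\to\mathbb Q(\zeta_{N_0})$ be the normalized trace. Since $N$ and $N_0$ have the same prime divisors, the Galois group consists of all residues $1+N_0x$ modulo $N$. So $\pi$ fixes $\mu_{N_0}$ and kills the rest of $\mu_N$.

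For $p\in P$ and $1\le t\le p-1$, define a linear map $\lambda_{p,t}\colon\mathbb Q(\zeta_p)\to\mathbb Q$ by
$$\lambda_{p,t}(1)=1,\qquad\lambda_{p,t}(\zeta_p^t)=-1,\qquad\lambda_{p,t}(\zeta)=0\ \text{ for all other }\zeta\in\mu_p.$$
This is well defined because the $p$ values sum to zero. The average of $\lambda_{p,t}$ over $t$ is the normalized trace.

We have $\mathbb Q(\zeta_{N_0})=\mathbb Q(\zeta_f)\otimes\bigotimes_{p\in P}\mathbb Q(\zeta_p)$. For a tuple $\mathbf t=(t_p)_{p\in P}$, set
$$\ell_{\mathbf t}=\Big(\mathrm{id}\otimes\bigotimes_{p\in P}\lambda_{p,t_p}\Big)\circ\pi.$$
Each $\ell_{\mathbf t}$ satisfies (1), as $-1\in\mu_f$. We choose the coordinates $t_p$ separately for the *small* primes $p\le r^2$ and the *large* primes $p>r^2$. Let $M$ be $f$ times the product of the small primes in $P$, so that $M\le4^{r^2}f$.

<u>Large primes.</u> We give all large coordinates a common value $j\in\{1,\dots,r^2\}$.

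Suppose $\zeta\in\mu_N\setminus\mu_M$. Then either $\pi(\zeta)=0$, or $\zeta$ has a nontrivial component at a large prime. In both cases $\ell_{\mathbf t}(\zeta)=0$ for all but at most one value of $j$, whatever the small coordinates are.

Write $\beta=\sum_i\xi_i$ with $\xi_i\in\mu_N$. Fewer than $r^2$ of the products $\xi_i\bar\xi_{i'}$ lie outside $\mu_M$, so some $j$ kills all of them. Group the $\xi_i$ by their cosets $c$ modulo $\mu_M$, and let $\beta_c$ be the resulting partial sums. For this $j$,
$$\ell_{\mathbf t}(\beta\bar\beta)=\ell_{\mathbf t}(\gamma),\qquad\text{where }\ \gamma=\sum_c\beta_c\bar\beta_c .$$
The number $\gamma$ is a sum of at most $r^2$ elements of $\mu_M$. It is totally positive, because some $\beta_c$ is nonzero.

<u>Small primes.</u> Let $\gamma$ be any totally positive sum of at most $r^2$ elements of $\mu_M$. The value $\ell_{\mathbf t}(\gamma)$ depends only on the small coordinates. Choose these uniformly at random, and let $\operatorname{tr}$ denote the normalized trace to $\mathbb Q$.

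The mean of $\operatorname{tr}\ell_{\mathbf t}(\gamma)$ is $\operatorname{tr}\gamma$. This is at least $1$ by the inequality of arithmetic and geometric means. On the other hand, $|\operatorname{tr}\ell_{\mathbf t}(\gamma)|\le r^2$ by (1). Hence $\ell_{\mathbf t}(\gamma)\ne0$ with probability at least $r^{-2}$.

There are at most $(M+1)^{r^2}$ possible $\gamma$. Make $q=2r^4(r^2+f)$ independent choices of the small coordinates. Since $\log(M+1)<2(r^2+f)$, the probability that some $\gamma$ is killed by all $q$ choices is at most
$$(M+1)^{r^2}e^{-q/r^2}<1.$$
So we may fix $q$ choices such that no $\gamma$ is killed by all of them. Combining them with the $r^2$ values of $j$ gives $\mathcal L$. □

**Algorithm 3.3** *Given a real cyclotomic integer $d\ge1$, calculate $m(d)$ as follows.*

(1) Let $f$ be the least even integer with $d\in\mathbb Q(\zeta_f)$.

(2) Let $r=L(2d)$.

(3) Set $m(d)=4r^6(r^2+f)(r^2+1)^f$.

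The Burnside-Brauer theorem [Bra64] says that if a faithful character takes $\nu$ values, then its first $\nu$ powers contain every irreducible character. By allowing conjugates, we get a bound independent of the number of values.

**Theorem 3.4** *Suppose $X$ generates the braided fusion category $\mathcal C$, and $d_X=d$. Then every simple object is a summand of a tensor product of at most $m(d)$ conjugates of $X$ over $\mathbb Q(d)$.*

**Proof** Proposition 3.1 applies with $K=\mathbb Q(d)$ by Lemma 2.2. For each character $\chi$, put $\beta_\chi=\chi(X)-d$. This vanishes exactly when $\chi=\operatorname{FPdim}$.

The conjugates of $\beta_\chi$ have absolute value at most $2d$, so $\beta_\chi$ is a sum of at most $r$ roots of unity. Choose a multiple $N$ of $f$ such that, for every $\chi$, these roots lie in $\mu_N$. Let $\mathcal L$ be given by Lemma 3.2.

Let $\Gamma=\operatorname{Gal}(\mathbb Q(\zeta_N)/\mathbb Q(\zeta_f))$, and extend each of its elements to $\mathbb Q^{ab}$. Every $\mathbb Q(\zeta_f)$-linear endomorphism of $\mathbb Q(\zeta_N)$ is a $\mathbb Q(\zeta_N)$-linear combination of elements of $\Gamma$. So we may write $\ell=\sum_{\sigma\in\Gamma}c_{\ell,\sigma}\sigma$ for each $\ell\in\mathcal L$. Define
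$$b_\ell=\sum_{\sigma\in\Gamma}c_{\ell,\sigma}\,(X^\sigma-d)\big((X^\sigma)^*-d\big)\in K_0(\mathcal C)\otimes\mathbb C.$$
Each $\sigma$ fixes $d$ and commutes with complex conjugation, so
$$\chi(b_\ell)=\ell(\beta_\chi\bar\beta_\chi).$$
By Lemma 3.2(1), this lies in the set $\Sigma$ of sums of at most $r^2$ elements of $\mu_f$. Note that $|\Sigma|\le(r^2+1)^f$.

Consider
$$z=\prod_{\ell\in\mathcal L}\ \prod_{a\in\Sigma\setminus\{0\}}(b_\ell-a).$$
If $\chi\ne\operatorname{FPdim}$, then $\chi(z)=0$ by Lemma 3.2(2). If $\chi=\operatorname{FPdim}$, then every $\chi(b_\ell)$ is zero, so $\chi(z)\ne0$. Hence $z$ is a nonzero multiple of $\sum_Yd_YY$, and every simple object has a nonzero coefficient in $z$.

But $z$ is a linear combination of products of at most $2|\mathcal L||\Sigma|\le m(d)$ conjugates of $X$. Every simple object must therefore occur in one of these products. □

### 3.2 The bounded case

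Fix a real abelian number field $K$ of degree $h$. We say $\mathcal C$ is *$\mu$-bounded* if every simple $Y$ has $d_Y\in K$ and $d_Y\le\mu$. Put
$$\Phi(\mu)=\mu^{12(2\mu^6+1)^h}.$$

**Lemma 3.5** *Suppose $\mathcal C$ is $\mu$-bounded and not pointed. There is a fusion subcategory $\mathcal F$ with $\operatorname{FPdim}\mathcal F\le\Phi(\mu)$ such that, for every non-invertible simple $Y$, the object $Y^*\otimes Y$ contains a nontrivial simple object of $\mathcal F$.*

**Proof** As $\Phi$ is increasing, we may assume $\mu=d_{Y_0}$ for a simple object $Y_0$. Then $\mu\ge\sqrt2$. The action in Proposition 3.1 factors through a finite group $\Gamma$.

Let $Y$ be simple and not invertible, and let $\sigma\in\Gamma$. The object $Y\otimes Y_0^\sigma$ has dimension greater than $\mu$, so it is not simple. By Frobenius reciprocity, $Y^*\otimes Y$ contains $U^\sigma$ for some nontrivial simple summand $U$ of $Y_0\otimes Y_0^*$.

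There are at most $\mu^2$ choices of $U$, so one of them works for at least $|\Gamma|/\mu^2$ elements $\sigma$. Also, $Y^*\otimes Y$ has at most $\mu^2$ simple summands. So this $U$ works for at most $\mu^2|\Gamma|/|\Gamma U|$ elements, where $\Gamma U$ is its orbit. It follows that $|\Gamma U|\le\mu^4$.

Let $V$ be the direct sum of the objects in all orbits of size at most $\mu^4$ which contain a nontrivial summand of $Y_0\otimes Y_0^*$. Let $\mathcal F$ be the subcategory generated by $V$. It remains to bound its dimension.

We have $d_V\le B:=\mu^6$, and $V$ is fixed by $\Gamma$. So each $\chi(V)$ is an algebraic integer of $K$ whose conjugates lie in $[-B,B]$. Two distinct algebraic integers of $K$ differ by at least $1$ in some real embedding. Hence $\chi(V)$ takes $\nu\le(2B+1)^h$ values.

By Lemma 2.2, the product of $V-\lambda$ over these values $\lambda\ne d_V$ is a nonzero multiple of $\sum_{Z\in\mathcal F}d_ZZ$. So every simple object of $\mathcal F$ occurs in some $V^{\otimes j}$ with $j<\nu$. Therefore
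$$\operatorname{FPdim}\mathcal F\le\Big(\sum_{j<\nu}B^j\Big)^2\le B^{2\nu}\le\Phi(\mu).\qquad\square$$

**Lemma 3.6** *In the setting of Lemma 3.5, let $\operatorname{Rep}(G)$ be the maximal Tannakian subcategory of $\mathcal E=\mathcal F\cap\mathcal F'$. Let $\mathcal D$ be the category of $\operatorname{Fun}(G)$-modules in $\mathcal F'$. Then:*

(1) *$|G|\le\Phi(\mu)$ and $\operatorname{FPdim}\mathcal C\le\Phi(\mu)^2\operatorname{FPdim}\mathcal D$;*

(2) *$\mathcal D$ is pointed or $\mu/2$-bounded;*

(3) *if $G$ is trivial, then $\mathcal F'$ is pointed.*

**Proof** The category $\mathcal E$ is centralized by $\mathcal F'$, so Theorem 2.6(2) applies to $\mathcal E\subseteq\mathcal F'$. Part (1) follows from Theorem 2.6(1) and the inequality $|G|\le\operatorname{FPdim}\mathcal F$.

Let $Y\in\mathcal F'$ be simple and not invertible. We claim $\Psi(Y)$ is not simple. By Lemma 3.5, $Y^*\otimes Y$ contains $\mathbf 1\oplus U$ for some nontrivial simple $U\in\mathcal F$. This $U$ also lies in $\mathcal F'$, and hence in $\mathcal E$. So $\Psi(U)$ is a nonzero sum of copies of $\mathbf 1$ and of the odd object $\delta$ of $\mathrm{sVec}$.

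Suppose $\Psi(Y)$ were simple. Then $\Psi(Y)^*\otimes\Psi(Y)$ would contain $\mathbf 1$ only once, and would not contain $\delta$ by Theorem 2.6(3). This is a contradiction.

The claim gives (3) at once. It also shows that each simple summand of $\Psi(Y)$ has dimension $d_Y/e$ for an integer $e\ge2$. As $\Psi$ is surjective, (2) follows. □

**Proposition 3.7** *Suppose $\mathcal C$ is $\mu$-bounded and $\mu<2^t$ for an integer $t$. Then there are a connected étale algebra $A$ and a pointed fusion subcategory $\mathcal P\subseteq\mathcal C_A^0$ with*
$$d_A\le\Phi(\mu)^t,\qquad\operatorname{FPdim}\mathcal C\le\Phi(\mu)^{2t}\operatorname{FPdim}\mathcal P.$$

**Proof** We induct on $t$. If $\mathcal C$ is pointed, take $A=\mathbf 1$. Otherwise form $\mathcal D$ as in Lemma 3.6. Either $\mathcal D$ is pointed or the inductive hypothesis applies to it. In both cases we obtain an algebra $A\in\mathcal D$ and a pointed $\mathcal P\subseteq\mathcal D_A^0$ which satisfy the bounds for $\mathcal D$ with $t-1$ in place of $t$.

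By Theorem 2.6(4), $A$ is a connected étale algebra in $\mathcal F'\subseteq\mathcal C$ of dimension at most $|G|\,\Phi(\mu)^{t-1}$, and
$$\mathcal D_A^0\simeq(\mathcal F')_A^0\subseteq\mathcal C_A^0 .$$
Now apply Lemma 3.6(1). □

### 3.3 Proof of Theorem 1.1

**Proof of Theorem 1.1** Every conjugate of $X$ has dimension $d$, so Theorem 3.4 gives $d_Y\le d^{m(d)}$. When $d$ is an integer we have $f=2$. Then $m(d)=O(r^{12})=O_\varepsilon(d^{24+\varepsilon})$ by Theorem 2.3, which proves (1).

By (1) and Lemma 2.2, $\mathcal C$ is $\mu$-bounded for $K=\mathbb Q(d)$ and $\mu=d^{m(d)}$. Proposition 3.7 now gives (2). □

**Proof of Corollary 1.2** We may assume $\mathcal C$ is not pointed. Take $\mathcal F$ as in Lemma 3.5; it is nontrivial. In case (a), $\mathcal F=\mathcal C$. In case (b), Lemma 3.6(3) shows that $\mathcal F'$ is pointed, and hence trivial. Either way, $\operatorname{FPdim}\mathcal C\le\Phi(d^{m(d)})$.

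This leaves finitely many fusion rings. By Ocneanu rigidity [ENO05], each has finitely many braided categorifications. □

## 4 Exponents

### 4.1 A divisibility test

The *formal codegree* of a character is $f_\chi=\sum_Y\chi(Y)\chi(Y^*)$. Ostrik [Ost09] showed that formal codegrees are $d$-numbers, which is the basis of the $d$-number test in [PT10]. We use a different constraint on the same numbers. It is an instance of a standard argument for orders with a unimodular trace form.

**Lemma 4.1** *The different of the field $K_\chi$ generated by the values of $\chi$ divides $f_\chi$.*

**Proof** Let $y$ lie in the inverse different. Then
$$z=\sum_Y\operatorname{Tr}_{K_\chi/\mathbb Q}\big(y\chi(Y)\big)\,Y^*$$
belongs to $K_0(\mathcal C)$. The characters $\tau\circ\chi$, for the embeddings $\tau$ of $K_\chi$, are distinct. Orthogonality therefore gives $\chi(z)=yf_\chi$. So $yf_\chi$ is an algebraic integer. □

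**Proposition 4.2** *Let $\mathcal C$ be an integral fusion category of dimension $n$, with its canonical spherical structure. Let $W\in Z(\mathcal C)$ be simple, and suppose $p^k$ divides the order of $\theta_W$. Then $n/d_W$ is an integer, and:*

(1) *if $p$ is odd and $p^k\ne3$, then $p^k$ divides $(n/d_W)^2$;*

(2) *if $p=2$ and $k\ge4$, then $2^{k-2}$ divides $(n/d_W)^2$.*

**Proof** The formal codegree of $\chi_W$ is $(n/d_W)^2$. It is an algebraic integer, so $n/d_W$ is an integer.

If $\sigma$ fixes $K_{\chi_W}$, then $\hat\sigma W=W$, and so $\sigma^2(\theta_W)=\theta_W$ by Theorem 2.4(3). Hence $K_{\chi_W}$ contains the subfield of $\mathbb Q(\zeta_{p^k})$ fixed by the square roots of $1$ modulo $p^k$. This is the maximal real subfield of $\mathbb Q(\zeta_{p^k})$ in case (1), and of $\mathbb Q(\zeta_{2^{k-1}})$ in case (2).

Normalize the $p$-adic valuation by $v(p)=1$. The different of $\mathbb Q(\zeta_{p^j})$ has valuation $j-\frac1{p-1}$. Its relative different over the maximal real subfield is generated by $\zeta_{p^j}-\zeta_{p^j}^{-1}$. So the different of our subfield has valuation
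$$k-\frac1{p-1}-\frac1{p^{k-1}(p-1)}>k-1\quad\text{in case (1)},$$
$$k-2-2^{3-k}>k-3\quad\text{in case (2)}.$$
By Lemma 4.1, this is a lower bound for the valuation of the integer $(n/d_W)^2$. □

### 4.2 Proof of Theorem 1.3

Let $H$ be a semisimple Hopf algebra of dimension $n$, and let $u\in D(H)$ be the Drinfeld element. It is central and acts on each simple module $W$ by $\theta_W^{-1}$. Its order is $\exp(H)$ by [EG99]. To handle the prime $2$, we sharpen the determinant argument of [EG99] by a factor of two.

**Lemma 4.3** *For every $D(H)$-module $X$, we have $\det(u|_X)^n=\omega^2$ for some $\omega\in\mu_n$.*

**Proof** Put $B=H^{*\mathrm{cop}}$, so that $D(H)=BH$. In terms of dual bases,
$$\mathcal R=\sum_i h_i\otimes h^i,\qquad u=\sum_i S(h^i)h_i,\qquad\Delta(u)=(\mathcal R_{21}\mathcal R)^{-1}(u\otimes u).$$
For an $H$-module $V$ and a $B$-module $V'$, let $\beta(V,V')$ be the determinant of $\mathcal R$ on $V\otimes V'$. The identity $(\Delta\otimes\mathrm{id})\mathcal R=\mathcal R_{13}\mathcal R_{23}$ gives
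$$\beta(V_1\otimes V_2,V')=\beta(V_1,V')^{\dim V_2}\,\beta(V_2,V')^{\dim V_1}.\tag{4.1}$$
Taking $V_2=H$ and using $V_1\otimes H\cong H^{\oplus\dim V_1}$, we see that all values of $\beta$ lie in $\mu_n$.

On the induced module $I(V)=D(H)\otimes_HV=B\otimes V$, the central element $u$ acts by
$$b\otimes v\mapsto\sum_ibS(h^i)\otimes h_iv.$$
Since $S^2=\mathrm{id}$, conjugating by $S\otimes\mathrm{id}$ turns this into the action of $\mathcal R_{21}$. Thus $\det(u|_{I(V)})=\beta(V,B)$.

Let $Q=I(\mathbb C)$. Then $\det(u|_Q)=1$ and $X\otimes Q\cong I(X)$. As a $B$-module, $Q\cong B$. As an $H$-module, $Q\cong\bigoplus_VV\otimes V^*$, summed over the simple modules [ENO05]. So $\beta(Q,X)=\beta(H,X)^2$ by (4.1).

Taking the determinant of $\Delta(u)$ on $X\otimes Q$ now gives
$$\beta(X,B)=\det(u|_X)^n\,\beta(X,B)^{-1}\,\beta(H,X)^{-2}.$$
The lemma holds with $\omega=\beta(X,B)\,\beta(H,X)$. □

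**Proof of Theorem 1.3** The Frobenius-Schur exponent of an integral fusion category $\mathcal C$ is the least common multiple of the orders of the twists in $Z(\mathcal C)$, and its prime divisors are those of $n$ [NS07]. Let $p^k>1$ be the exact power of $p$ dividing the order of some $\theta_W$. Then $p$ divides $n$.

If $p$ is odd, then $p^k$ divides $n^2$, either because $p^k=3$ or by Proposition 4.2(1). If $p=2$, then $2^k$ divides $4n^2$, either because $k\le3$ or by Proposition 4.2(2). This proves the statement about fusion categories.

Now let $\mathcal C=\operatorname{Rep}(H)$ and $p=2$. Write $2^a$ and $2^j$ for the exact powers of $2$ dividing $n$ and $d_W$, so that $a\ge1$ and $j\le a$. We must show $k\le2a$.

<u>Case 1:</u> Suppose $j\le1$. Since $n$ is even, Lemma 4.3 gives $\theta_W^{d_Wn^2/2}=1$. Hence $k\le j+2a-1\le2a$.

<u>Case 2:</u> Suppose $j\ge2$. Then $a\ge2$, so we may assume $k\ge4$. Proposition 4.2(2) gives $k-2\le2a-2j$, and hence $k\le2a$. □

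## A Table of effective constants

| Constant | Value |
|:---:|:---|
| $f$ | least even integer with $d\in\mathbb Q(\zeta_f)$ |
| $h$ | $[\mathbb Q(d):\mathbb Q]$ |
| $r$ | $L(2d)$, from Theorem 2.3 |
| $m(d)$ | $4r^6(r^2+f)(r^2+1)^f$ |
| $\mu$ | $d^{m(d)}$ |
| $\Phi(\mu)$ | $\mu^{12(2\mu^6+1)^h}$ |
| $J(d)$ | $\Phi(\mu)^{2(\lfloor\log_2\mu\rfloor+1)}$ |
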